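\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\bs}[1]{\boldsymbol{#1}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\PP}{\mathscr{P}}
\newcommand{\bu}{\bs{u}}
\newcommand{\one}{\bs{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\av}[1]{\left\langle#1\right\rangle}

\title{\textbf{Sharp scaling laws for optimal scalar transport between walls\\ in two and three dimensions}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
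We determine, up to universal constants, the largest heat flux that an incompressible no-slip flow of enstrophy $\PP$ can carry between two parallel walls, for every $\PP$ and all horizontal periods. Kumar (\textit{Nonlinearity} 37, 2024) showed that steady three-dimensional flows attain the rate $\PP^{1/3}$, with a prefactor that degenerates in narrow domains. He conjectured that steady two-dimensional flows cannot exceed the rate $\PP^{1/3}/\log^{4/3}\PP$ of the branching flows of Tobasco and Doering. Our scaling law for steady flows gives the optimal form of his theorem and proves his conjecture. It also describes the transition between the two: in a slab, the logarithm disappears exactly when the width is at least of order $\PP^{-7/24}\log^{-1/4}\PP$. Time-periodic flows attain $\PP^{1/3}$ already in two dimensions, where they therefore outperform all steady flows by an unbounded factor. As an application, steady two-dimensional Rayleigh--B\'enard convection between no-slip walls obeys $Nu\lesssim Ra^{1/2}/\log^2Ra$.
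\end{abstract}

{\hypersetup{linkcolor=black}\tableofcontents}

\section{Introduction}
\subsection{Motivation}
Stirring a fluid increases the rate at which it carries heat from a hot wall to a cold one. Between no-slip walls, the mean power spent on stirring is proportional to the enstrophy of the flow, and any smooth incompressible flow can be driven by a suitable body force. The design of an ideal heat exchanger thus reduces to maximizing the heat flux over velocity fields of given enstrophy. The maximum also limits the heat transfer in natural convection.

This paper determines the order of that maximum. In particular, we find what is gained from a third dimension, how wide the third dimension has to be, and what is gained from time dependence.

\subsection{Problem setup}
We use nondimensional variables and the domain
\[
\Omega=\mathbb T_{l_x}\times\mathbb T_{l_y}\times(0,1),\qquad 0\le l_x\le l_y,\qquad \ell:=\min\{l_y,1\}>0,
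\]
where $\mathbb T_l=\mathbb R/l\mathbb Z$. \emph{The value $l_x=0$ stands for the two-dimensional problem} in the $(y,z)$-plane. The temperature solves
\begin{equation}\label{eq:T}
\partial_tT+\bu\cdot\nabla T=\Delta T,\qquad T|_{z=0}=1,\qquad T|_{z=1}=0 .
\end{equation}
Angle brackets denote the volume average, or, for time-dependent quantities, the limit superior of its long-time average. The heat transfer is $Q(\bu)=\av{|\nabla T|^2}$; it does not depend on the initial temperature. We call a bounded velocity field admissible if
\[
\nabla\cdot\bu=0,\qquad \bu|_{\partial\Omega}=\bs0,\qquad \av{|\nabla\bu|^2}\le\PP .
\]
Let $Q^u_{\max}(\PP)$ be the supremum of $Q$ over all admissible fields. Let $Q^s_{\max}(\PP)$ be the supremum over the steady ones, for which we take $T$ to be steady too. Throughout, the constants implicit in $\lesssim$, $\gtrsim$, $\sim$ and $O(\cdot)$ are universal.

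\subsection{Previous work and the present results}
Hassanzadeh, Chini and Doering \cite{HCD} introduced the wall-to-wall problem. In two and three dimensions one has
\begin{equation}\label{eq:classical}
Q^u_{\max}(\PP)-1\lesssim\PP^{1/3}\qquad\text{for all }\PP,\ l_x,\ l_y .
\end{equation}
This is proved in \cite[Section 2]{DT}, and goes back to bounds on convection \cite{Howard,DC,Seis}. Tobasco and Doering \cite{TD,DT} constructed steady two-dimensional branching flows with $Q\gtrsim\PP^{1/3}/\log^{4/3}\PP$ for large $\PP$. Computations by Motoki, Kawahara and Shimizu \cite{MKS} indicated that there is no logarithm in three dimensions, and Kumar \cite[Theorem 1.1]{K} confirmed this by proving
\begin{equation}\label{eq:kumar}
Q^s_{\max}(\PP)\gtrsim\min\{l_x,1\}^{8/3}\,\PP^{1/3}\qquad\text{for }\PP\gtrsim1+l_x^{-2}.
\end{equation}
For the two-dimensional problem, he conjectured that $Q^s_{\max}=o(\PP^{1/3})$ and, more strongly, that the Tobasco--Doering rate is optimal \cite[Conjectures 1.3 and 1.4]{K}. Alben's computations \cite{Alben} are consistent with that rate, but to our knowledge no upper bound of smaller order than \eqref{eq:classical} was known. Souza, Tobasco and Doering \cite{STD} asked whether steady flows are optimal. Alben, Wang and Vuong \cite{AWV} found numerically that unsteady perturbations improve the best computed steady planar flows by up to $7\%$.

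To state our results, define
\begin{equation}\label{eq:L}
\Lambda=\Lambda(\PP):=\log\big(e+\ell\PP^{1/6}\big),\qquad
L=L(\PP):=\log\left(e+\frac{\PP^{1/6}}{1+l_x^4\,\PP^{4/3}\Lambda}\right).
\end{equation}

\begin{theorem}[Steady case]\label{thm:steady}
For all $\PP>0$ and $0\le l_x\le l_y$,
\[
Q^s_{\max}(\PP)-1\sim\min\left\{\ell^4\PP,\ \frac{\PP^{1/3}}{L^{4/3}}\right\}.
\]
\end{theorem}

\begin{theorem}[Unsteady case]\label{thm:unsteady}
For all $\PP>0$ and $0\le l_x\le l_y$,
\[
Q^u_{\max}(\PP)-1\sim\min\big\{\ell^4\PP,\ \PP^{1/3}\big\}.
\]
The lower bound is attained by smooth, time-periodic, two-dimensional flows.
\end{theorem}

Setting $l_x=0$ proves both of Kumar's conjectures and answers the question of \cite{STD} in two dimensions.

\begin{corollary}\label{cor:2D}
In two dimensions, for $\PP\ge2\ell^{-6}$,
\[
Q^s_{\max}(\PP)\sim\frac{\PP^{1/3}}{\log^{4/3}\PP},\qquad Q^u_{\max}(\PP)\sim\PP^{1/3}.
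\]
\end{corollary}

\begin{remark}
Theorem \ref{thm:steady} implies \eqref{eq:kumar}, because $L\lesssim\log(e+1/l_x)$ and $1+\ell^4\PP\ge\ell^{4/3}\PP^{1/3}$. It shows moreover that $Q^s_{\max}\sim\PP^{1/3}$, with constants independent of the domain, once $\PP\ge\max\{\ell^{-6},l_x^{-24/7}\}$.
\end{remark}

\begin{remark}
Let $l_y\ge1$ and $\PP\to\infty$. Then $Q^s_{\max}/\PP^{1/3}$ stays bounded away from zero if and only if $l_x\PP^{7/24}\log^{1/4}\PP$ does. If $l_x\le\PP^{-a}$ for a fixed $a>7/24$, the third dimension gains only a bounded factor.
\end{remark}

\subsection{Overview and philosophy of the proof}
Apart from Proposition \ref{prop:var}, this subsection is informal and is not used in the proofs.

\subsubsection{The variational principle}
A \emph{trial pair} consists of a smooth divergence-free field $\bu$ and a smooth scalar $\xi$, both vanishing on the walls and periodic in time with a common period. Write $\norm f=\av{|f|^2}^{1/2}$ and $\norm f_{-1}=\norm{\nabla\Delta^{-1}f}$, where $\Delta^{-1}$ is taken with zero Dirichlet data. The transport, nonlocal and dissipation terms of the pair are
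\[
F=\av{u_z\xi},\qquad A=\norm{\partial_t\xi+\bu\cdot\nabla\xi}_{-1}^2,\qquad B=\norm{\nabla\bu}^2+\norm{\nabla\xi}^2 .
\]
We call $\partial_t\xi+\bu\cdot\nabla\xi$ the \emph{defect}. Our lower bounds rest on the following form of the variational principle of Doering and Tobasco, whose short proof is recalled in Appendix \ref{app}.

\begin{proposition}[\cite{DT}]\label{prop:var}
Every nonzero trial pair satisfies $Q^u_{\max}(\PP)-1\ge\frac12F^2/(A+B^2/\PP)$. If the pair is steady, the same bound holds for $Q^s_{\max}$.
\end{proposition}

\subsubsection{The obstruction in two dimensions}
A steady planar flow advects heat along the level sets of its streamfunction $\psi$, and the hot wall lies in $\{\psi=0\}$. The streamlines with $|\psi|<\lambda$ cannot economically carry a flux $Q$ above the height $\lambda^2/Q$. Heat must therefore diffuse across the region $\{\lambda<|\psi|<2\lambda\}$ for each dyadic $\lambda$ between $1$ and $Q^{1/2}$. There are about $\log\PP$ such regions, and they have to share the thermal dissipation. We turn this into a proof by testing \eqref{eq:T} with a function of $\psi$ and $z$. Test functions of $z$ alone give \eqref{eq:classical}, as in \cite{Seis,DT}. Test functions adapted to streamlines have been used for cellular flows in \cite{FP}.

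\subsubsection{Branching in a thin domain}
As in \cite{TD,DT,K}, our steady flows consist of vertical columns whose period $r$ is halved repeatedly, from $\sqrt\delta$ in the bulk to $\delta\approx\PP^{-1/3}$ at the wall. A planar halving contributes $\delta$ to $A$ and $1/\delta$ to $B$, and the logarithm counts these steps. Kumar's insight is that halving is cheaper when streams can pass one another in a third direction.

In a thin domain, however, dependence on $x$ is expensive, and it should be confined to a small area. We accelerate each stream to a speed $U$, which reduces its width to $r/U$, and rearrange it only there. The acceleration adds $U^2/(r\Lambda)$ to $B$, where the factor $\Lambda$ is gained from a logarithmic cutoff. The rearrangement adds $r/(l_x^2U)$. Both can be kept below $1/\delta$ when $r\lesssim l_x^4\Lambda/\delta^3$, and $L$ counts the remaining scales. The construction has three steps.
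\begin{itemize}
\item \underline{Step I:} rearrange the cross-section of a single stream.
\item \underline{Step II:} insert this rearrangement into a layer that halves the period.
\item \underline{Step III:} stack the layers and choose their parameters.
\end{itemize}
For the matching upper bound, we apply the planar argument to the $x$-averaged flow, after removing the regions where that flow is fast.

\subsection{Organization of the paper}
Section \ref{sec:prelim} collects notation and elementary estimates. Section \ref{sec:upper} proves the upper bound in Theorem \ref{thm:steady}; the two-dimensional case is complete at the end of Section \ref{sec:2D}. Section \ref{sec:stepIII} carries out Step III, and Section \ref{sec:layers} Steps I and II. Section \ref{sec:cutoff} supplies the cutoff needed for the three-dimensional upper bound. Theorem \ref{thm:unsteady} is proved in Section \ref{sec:unsteady}, and Section \ref{sec:discussion} gives two applications.

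\section{Notation and preliminaries}\label{sec:prelim}
In the $(y,z)$-plane we write $\nabla^\perp\psi=(-\partial_z\psi,\partial_y\psi)$. Fix $\sigma=10^{-3}$ and an even function $\chi\in C_c^\infty(-2,2)$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. For $0<\eps\le1/10$, fix a smooth, even, $1$-periodic function $k_\eps$ of mean one which vanishes within distance $\eps$ of $\mathbb Z$, is constant at distance at least $2\eps$ from $\mathbb Z$, and satisfies $|k_\eps|+\eps|k_\eps'|\lesssim1$. The constant value is $1+O(\eps)$, so $\int_0^1|k_\eps-1|\lesssim\eps$. Whenever we concatenate smooth paths, we first reparametrize them to be stationary near their ends.

The fluctuation $\theta=T-(1-z)$ vanishes on the walls and satisfies
\begin{equation}\label{eq:theta}
\partial_t\theta+\bu\cdot\nabla\theta-\Delta\theta=u_z,\qquad Q-1=\norm{\nabla\theta}^2=\av{u_z\theta}.
\end{equation}
The horizontal mean of $u_z$ is zero. Poincar\'e's inequality, applied horizontally if $l_y\le1$ and vertically otherwise, therefore gives $\av{u_z\theta}\le\ell^2\PP^{1/2}\norm{\nabla\theta}$. Together with \eqref{eq:classical}, this yields
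\begin{equation}\label{eq:easy}
Q^s_{\max}-1\le Q^u_{\max}-1\lesssim\min\{\ell^4\PP,\PP^{1/3}\}.
\end{equation}
Duality and Poincar\'e's inequality in a strip next to a wall show that
\begin{equation}\label{eq:wall}
\norm f_{-1}^2\lesssim r\quad\text{if $|f|\lesssim1/r$ and $f$ is supported within distance $O(r)$ of the walls.}
\end{equation}
The next lemma will be used for both the upper and the lower bounds.

\begin{lemma}\label{lem:parts}
Let $\psi$ and $\zeta$ be smooth functions on $\mathbb R^2$ or $\mathbb T_{l_y}\times\mathbb R$, with $\zeta$ compactly supported. Let $\Phi:\mathbb R^2\to\mathbb R^2$ be Lipschitz. For every $\lambda>0$,
\[
\int_{\{|\psi|<\lambda\}}\zeta\,\Phi(\nabla\psi)\cdot\nabla\psi\le\lambda\int\big|\nabla\cdot\big(\zeta\,\Phi(\nabla\psi)\big)\big| .
\]
\end{lemma}
\begin{proof}
The field $\one_{\{|\psi|<\lambda\}}\nabla\psi$ is the gradient of the truncation of $\psi$ at $\pm\lambda$. Integrate by parts.
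\end{proof}

\section{Transport across streamlines: Proof of the upper bound in Theorem \ref{thm:steady}}\label{sec:upper}
By \eqref{eq:easy}, it suffices to prove $Q\lesssim\PP^{1/3}L^{-4/3}$ for steady admissible flows when $L$ exceeds a large universal constant.

The maximum principle gives $0\le T\le1$. The energy estimate for the difference of two solutions then gives $\norm{\nabla(T_1-T_2)}\le\norm{\bu_1-\bu_2}$. By density, we may thus assume that $\bu$ is smooth and compactly supported in $\Omega$.

Let a bar denote the average in $x$, and let $\bs v=(u_y,u_z)$. Then $\ol{\bs v}=\nabla^\perp\psi$, where $\psi(y,z)=-\int_0^z\ol u_y\,dz'$. This function is smooth and periodic in $y$. It extends by zero to $z\le0$ and by a constant to $z\ge1$, and $\norm{\nabla^2\psi}^2\le\PP$. Put $\bs q=\ol{(\bs v-\ol{\bs v})(T-\ol T)}$. Poincar\'e's inequality in $x$ and $|T-\ol T|\le1$ give
\begin{equation}\label{eq:q}
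\norm{\bs q}\le l_x\PP^{1/2},\qquad\av{|\bs q|}\le l_x^2\,\PP^{1/2}Q^{1/2}.
\end{equation}
In two dimensions the bars can be dropped and $\bs q=\bs0$. If $\varphi(y,z)$ is Lipschitz and has the same boundary values as $T$, testing \eqref{eq:T} with $\varphi-T$ gives
\begin{equation}\label{eq:flux}
Q=\av{\big(\nabla\ol T-\ol T\,\nabla^\perp\psi-\bs q\big)\cdot\nabla\varphi}.
\end{equation}

\subsection{The test function}
\begin{lemma}\label{lem:test}
Let $N\ge1$ be an integer, put $s=(\PP/N)^{1/6}$, and assume $2^N\le s$. There is $j\in\{1,\dots,N\}$ for which the following holds. Set
\[
h=4^{-j},\qquad\lambda=2^{-j}s,\qquad\phi=\chi(\psi/\lambda)\,\chi(z/h),\qquad
\Sigma=\{\lambda<|\psi|<2\lambda\}\cup\{h<z<2h\}.
\]
Then $\nabla^\perp\psi\cdot\nabla\phi=\partial_y\Gamma$ for a periodic function $\Gamma$, both $\nabla\phi$ and $\Gamma$ vanish in $\Omega\setminus\Sigma$, and
\[
\norm{\nabla\phi}+\norm\Gamma\lesssim s,\qquad\norm{\one_\Sigma\nabla\ol T}^2\lesssim Q/N .
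\]
\end{lemma}
\begin{proof}
Write $h_j$ and $\Sigma_j$ to indicate the dependence on $j$. Each point lies in at most two of the sets $\Sigma_j$, so $\sum_j\norm{\one_{\Sigma_j}\nabla\ol T}^2\le2Q$. Let
\[
m_j=\av{\one_{\{z<4h_j\}}|\nabla^2\psi|},\qquad b_i=\norm{\one_{\{h_i<z<4h_i\}}\nabla^2\psi}.
\]
The Cauchy--Schwarz inequality gives $2^jm_j\le2\sum_{i\ge j}2^{j-i}b_i$. Since $\sum_ib_i^2\le\PP$, Young's convolution inequality gives $\sum_j4^jm_j^2\lesssim\PP$. Hence some $j\le N$ satisfies both
\[
\norm{\one_{\Sigma_j}\nabla\ol T}^2\lesssim Q/N\qquad\text{and}\qquad m_j\lesssim2^{-j}(\PP/N)^{1/2}=\lambda s^2 .
\]
Fix this $j$. Lemma \ref{lem:parts}, with $\Phi$ the identity and $\zeta=\chi(z/2h)$, gives
\[
\av{\one_{\{|\psi|<2\lambda,\ z<2h\}}|\nabla\psi|^2}
\lesssim\lambda\av{\one_{\{z<4h\}}\big(|\nabla^2\psi|+h^{-1}|\partial_z\psi|\big)}\lesssim\lambda m_j ,
\]
where the last step uses the no-slip condition $\partial_z\psi|_{z=0}=0$. Therefore $\norm{\nabla\phi}^2\lesssim h^{-1}+m_j/\lambda\lesssim s^2$. Finally, $\nabla^\perp\psi\cdot\nabla\psi=0$, so we can take
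\[
\Gamma=h^{-1}\chi'(z/h)\int_0^\psi\chi(t/\lambda)\,dt .
\]
This function is $O(\lambda/h)$ on $\{h<z<2h\}$ and zero elsewhere in $\Omega$. Thus $\norm\Gamma\lesssim\lambda h^{-1/2}=s$.
\end{proof}

\subsection{Two dimensions}\label{sec:2D}
Take $N=\lfloor\frac1{12}\log_2\PP\rfloor$ in Lemma \ref{lem:test} and $\varphi=\phi$ in \eqref{eq:flux}. An integration by parts in $y$ gives
\[
Q=\av{\nabla T\cdot\nabla\phi}+\av{\Gamma\,\partial_yT}\lesssim s\,(Q/N)^{1/2}.
\]
Hence $Q\lesssim s^2/N=\PP^{1/3}N^{-4/3}$, which is the required bound.

\subsection{Three dimensions}
To control the term containing $\bs q$, we discard the part of the plane where $\nabla\psi$ is large. The following proposition, proved in Section \ref{sec:cutoff}, does this while cutting few streamlines.

\begin{proposition}\label{prop:cutoff}
There is a universal constant $C_0$ with the following property. Let $\psi$ be as above, let $\lambda,V>0$, and let $J\ge1$ be an integer. Assume that $n:=\PP/V^2\ge1/\ell$, and put $U=C_0V\sqrt J$ and $W=\{|\psi|<2\lambda\}$. Then there is an $l_y$-periodic Lipschitz function $g(y,z)$ with values in $[0,1]$, equal to $1$ on $z=0$, such that
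\begin{enumerate}
\item[(i)] $\norm{\nabla g}^2\lesssim n$,
\item[(ii)] $\av{\one_W|\nabla\psi||\nabla g|}\lesssim\lambda n$,
\item[(iii)] $\av{g\,\one_{W\cap\{|\nabla\psi|>4U\}}|\nabla\psi|^2}\lesssim2^{-J}\ell\,\lambda nV$.
\end{enumerate}
\end{proposition}

Let $R=\PP^{1/6}$, $N=\lfloor L/100\rfloor$ and $\kappa=2^N$. Since $L$ is large, \eqref{eq:L} implies
\[
R\gtrsim\kappa^{100},\qquad l_x^4R^7\Lambda\lesssim\kappa^{-100}.
\]
Thus Lemma \ref{lem:test} applies, and it gives $\kappa^{-2}R\le\lambda\le s\le R$ and $h^{-1}\le\kappa^2$. We have $Q\lesssim R^2$ by \eqref{eq:classical}, so \eqref{eq:q} becomes
\begin{equation}\label{eq:q2}
\norm{\bs q}\lesssim\kappa^{-25}R^{5/4},\qquad\av{|\bs q|}\lesssim\kappa^{-50}R^{1/2}\Lambda^{-1/2}.
\end{equation}

If $\ell R<\kappa^2$, replace $l_y$ by an integer multiple for which $\kappa^2\le\ell R\le2\kappa^2$. This changes no averages, and we keep the original values of $\Lambda$ and $L$. In either case we can apply Proposition \ref{prop:cutoff} with
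\[
V=\kappa R^{5/2},\qquad n=\kappa^{-2}R\ge1/\ell,\qquad J=\lceil\log_2(\ell R)\rceil\lesssim\Lambda+N .
\]
In particular $U\lesssim\kappa^2R^{5/2}\Lambda^{1/2}$. Insert $\varphi=g\phi$ in \eqref{eq:flux}, and integrate the term $g\ol T\,\partial_y\Gamma$ by parts. This gives
\begin{equation}\label{eq:main}
Q\lesssim s(Q/N)^{1/2}+\big(s+Q^{1/2}+\norm{\bs q}\big)\norm{\nabla g}+\av{\one_W|\nabla\psi||\nabla g|}+\av{g|\bs q||\nabla\phi|}.
\end{equation}
By (i), the second term is $O(R^{7/4})$. By (ii), the third is $O(\kappa^{-2}R^2)$. In the fourth we use $|\nabla\phi|\lesssim h^{-1}+\one_W|\nabla\psi|/\lambda$ and treat the set $\{|\nabla\psi|>4U\}$ separately. By (iii) and \eqref{eq:q2},
\[
\av{g|\bs q||\nabla\phi|}\lesssim\av{|\bs q|}\Big(\frac1h+\frac U\lambda\Big)+\norm{\bs q}\Big(\frac{nV}{R\lambda}\Big)^{1/2}
\lesssim\kappa^{-46}R^2+\kappa^{-24}R^2 .
\]
Now \eqref{eq:main} yields $Q\lesssim s^2/N+4^{-N}R^2\lesssim\PP^{1/3}L^{-4/3}$. \qed

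\section{Step III of the construction: Proof of the lower bound in Theorem \ref{thm:steady}}\label{sec:stepIII}
A \emph{profile} is a pair $(p,\beta)$ of functions in $C_c^\infty(0,1)$, extended periodically. Its \emph{column} of period $r$ is the pair of fields
\[
\bu=p'(y/r)\,\bs e_z,\qquad\xi=\beta(y/r),
\]
with streamfunction $rp(y/r)$ and flux $\int_0^1p'\beta$. Fix a nonzero function $\gamma\in C_c^\infty(-\sigma,\sigma)$ with $\gamma\ge0$, and a \emph{standard profile} $(p_0,\beta_0)$ with
\[
p_0(y)=y-\tfrac12\ \text{ on }[\tfrac18,\tfrac78],\qquad\beta_0(y)=\gamma(y-\tfrac12)\ \text{ on }[0,1].
\]
Its flux is $F_0=\int\gamma>0$.

A \emph{layer} is a smooth, steady, horizontally periodic pair $(\bu,\xi)$ on a slab $0\le z\le h$ which agrees with a column near each face and satisfies
\[
\nabla\cdot\bu=0,\qquad\bu\cdot\nabla\xi=\nabla\cdot\bs w\quad\text{for a periodic field $\bs w$ with $w_z=0$.}
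\]
The horizontal mean of $u_z\xi$ is then independent of $z$. For a layer, $A$ and $B$ denote the integrals of $|\bs w|^2$ and of $|\nabla\bu|^2+|\nabla\xi|^2$ per unit horizontal area. Since $\norm{\nabla\cdot\bs w}_{-1}\le\norm{\bs w}$, we may add these costs when stacking layers. The next proposition is proved in Section \ref{sec:layers}. Part (i) is a version of the branching layer of \cite{TD,DT}.

\begin{proposition}\label{prop:layers}
The standard columns of periods $r$ and $r/2$ can be joined in the following two ways.
\begin{enumerate}
\item[(i)] For any $h\ge r$, by a planar layer of height $h$ and period $r$ with $A\lesssim r^2/h$ and $B\lesssim h/r^2$.
\item[(ii)] Let $m\ge1$ be an integer, $M=2^{m-1}$, $U\ge2$, $0<\eps\le1/10$ and $0<\alpha\le r/U$. Then they can be joined by a layer of height $O(M^2r)$, with period $\alpha$ in $x$ and $Mr$ in $y$, such that
\[
A\lesssim\frac{\eps^2\alpha^2U}{r},\qquad
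B\lesssim\frac1r\Big(M^2+MU+\frac{U^2}{m}\Big)+\frac{r}{\eps\alpha^2U}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:steady}]
Let $\delta>0$, and let $c$ be a small universal constant. Choose $r_0$ such that $l_y/r_0$ is a power of two and
\begin{equation}\label{eq:scales}
\frac c2<\frac{r_0}{\min\{\ell,\sqrt\delta\}}\le c,\qquad\text{and put}\qquad r_k=2^{-k}r_0,\qquad K=\min\{k\ge0:r_k\le\delta\}.
\end{equation}
Then $r_K^{-1}+r_0^{-2}\lesssim\delta^{-1}+\ell^{-2}$. Define
\[
\Lambda_\delta=\Lambda(\delta^{-3}),\qquad r_c=\frac{l_x^4\Lambda_\delta}{\delta^3},\qquad
L_\delta=L(\delta^{-3})=\log\Big(e+\frac{\sqrt\delta}{\delta+r_c}\Big).
\]
For each $r=r_k$ with $k<K$ we choose a layer that halves the period. Any such $r$ satisfies $\delta<r<\sqrt\delta<1$. We use a layer of type (ii) if $r_c\ge\max\{r,\delta^{3/4}\}$, and one of type (i) otherwise.

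\emph{Planar layers.} Take $h=r^2/\delta$, so that $A\lesssim\delta$ and $B\lesssim1/\delta$. There are $O(L_\delta)$ such layers. Indeed, if $r_c\ge\delta^{3/4}$, their periods lie between $r_c$ and $\sqrt\delta$. If $r_c<\delta^{3/4}$, then $L_\delta\gtrsim\log(e/\delta)\gtrsim K$.

\emph{Three-dimensional layers.} Put $\mu=r/\delta>1$, and let $M=2^{m-1}$ be the largest power of two not exceeding $\min\{\mu^{1/4},\ell/r\}$. Then $l_y/(Mr)$ is an integer, and $m\sim\min\{\log2\mu,\log(2\ell/r)\}$. We have $\Lambda_\delta\lesssim\log(2\ell/r)$ by \eqref{eq:scales}. Since $r_c\ge\delta^{3/4}$, we also have $\Lambda_\delta\lesssim\log(2r_c/\delta)=\log2\mu+\log(r_c/r)$. Consequently
\begin{equation}\label{eq:m}
\Lambda_\delta/m\lesssim(r_c/r)^{1/2}.
\end{equation}
Choose
\[
\eta=\max\big\{\mu^{-1/10},(r/r_c)^{1/14}\big\}\le1,\qquad U=2\sqrt{\eta\mu m}\ge2,\qquad\eps=\frac{\eta^2}{10},\qquad\alpha_*^2=\frac{\delta r}{\eta^3U}.
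\]
By \eqref{eq:m},
\[
\Big(\frac{\alpha_*}{l_x}\Big)^4\sim\frac{r}{r_c}\,\frac{\Lambda_\delta}{\eta^7m}\lesssim1,\qquad
\Big(\frac{\alpha_*U}{r}\Big)^4\sim\frac{m}{\eta^5\mu}\lesssim1 .
\]
Hence there is $\alpha\sim\alpha_*$ such that $\alpha\le r/U$ and $l_x/\alpha$ is an integer. With these parameters $M^2+MU+U^2/m\lesssim\eta\mu$, and Proposition \ref{prop:layers} gives
\[
A\lesssim\eta\,\delta,\qquad B\lesssim\eta/\delta .
\]
The sum of $\eta$ over the periods $r_k\in(\delta,r_c]$ is $O(1)$.

\emph{Assembly.} Every layer has height $O(r^2/\delta)$, so the total height is $O(c^2)$. Stack the layers below the plane $z=1-2r_K$, with the finest on top. Above them, use the standard column of period $r_K$, with its streamfunction and scalar multiplied by $1-\chi((1-z)/r_K)$. This boundary layer has nonnegative flux and $B\lesssim1/r_K$, and it contributes $O(r_K)$ to $A$ by \eqref{eq:wall}. Below the stack, down to $z=1/2$, use the standard column of period $r_0$, for which $B\lesssim r_0^{-2}$. Extend the fields across $z=1/2$ so that $u_x,u_y$ are odd and $u_z,\xi$ are even. For small $c$ we obtain a steady trial pair with
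\[
F\ge F_0/2,\qquad A\lesssim L_\delta\,\delta,\qquad B\lesssim L_\delta/\delta+\ell^{-2}.
\]

Finally, take $\delta=(L/\PP)^{1/3}$. For $t\ge1$ we have $\Lambda(\PP)\le t\Lambda(\PP/t)$, and hence $L(\PP/t)\le L(\PP)+3\log t$. With $t=L$ this gives $L_\delta\lesssim L$. Therefore
\[
A+B^2/\PP\lesssim L^{4/3}\PP^{-1/3}+(\ell^4\PP)^{-1},
\]
and Proposition \ref{prop:var} completes the proof.
\end{proof}

\section{Construction of the branching layers: Step I and Step II}\label{sec:layers}
\subsection{Step I: Rearranging the cross-section of a stream}
Set $\iota=3/32$. We need two operations on stripes. The first splits a stripe in two, and the second translates a stripe:
\begin{align}
\gamma^-(Y)&=\gamma(Y),&\gamma^+(Y)&=\gamma(2Y)+\gamma(2Y-\tfrac18);\label{eq:split}\\
\gamma^-(Y)&=\gamma(2Y-\tfrac18),&\gamma^+(Y)&=\gamma(2Y).\label{eq:shift}
\end{align}
We perform them by cutting the stripes into pieces, at the price of a small defect.

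\begin{lemma}\label{lem:cross}
Let $\gamma^\pm$ be given by \eqref{eq:split} or \eqref{eq:shift}, and let $0<\eps\le1/10$. There are smooth functions $H,\Xi,E$ of $(t,X,Y)\in\mathbb R\times\mathbb T_1\times\mathbb R$, supported in $\{|Y|<\iota\}$, such that $H=E=0$ and $\Xi=\gamma^\pm(Y)$ for $\pm t\ge\iota/2$, and
\[
\Xi_t-H_Y\Xi_X+H_X\Xi_Y=E_X,\qquad|E|\lesssim\eps,\qquad
\sup_t\iint\big(|\nabla^2H|^2+|\nabla\Xi|^2\big)\,dX\,dY\lesssim\frac1\eps .
\]
Here subscripts denote derivatives, and $\nabla$ acts in all three variables.
\end{lemma}
\begin{proof}
We first break up a single stripe $b(Y)$. Let $\nu=4$ for the wide stripe $\gamma(Y)$ and $\nu=2$ for a narrow one. With $H=0$, interpolate linearly from $b(Y)$ to $k_\eps(\nu X)b(Y)$. The function $k_\eps(\nu X)-1$ has a periodic primitive of size $O(\eps)$, which provides $E$. The stripe now consists of $\nu$ pieces, with piece $i$ lying in $i/\nu<X<(i+1)/\nu$ for $0\le i<\nu$.

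Next, slide piece $i$ in the $Y$-direction by $d_i=3\sigma\big(i-\frac{\nu-1}2\big)$. Since $\sum_id_i=0$, there is a periodic piecewise linear function of $X$ with slopes $d_i$. Round off its corners within distance $\eps/\nu$, where $\Xi$ vanishes. Multiply it by a fixed cutoff in $Y$ that equals one within $6\sigma$ of the center of the stripe and vanishes beyond $7\sigma$. This streamfunction translates the pieces exactly, and the integral of its squared Hessian is $O(1/\eps)$.

Apply this procedure to each stripe of $\gamma^-$, and separately to each stripe of $\gamma^+$. The two resulting configurations have the same number of pieces. Every piece is a copy of $k_\eps(X)\gamma(Y)|_{[0,1]\times[-\sigma,\sigma]}$, rescaled to a rectangle of area $\sigma/2$ and $X$-width at most $1/2$. In each configuration, the $Y$-projections of the rectangles are pairwise disjoint.

Match the rectangles in the order of these projections. Interpolate their centers and $Y$-widths linearly, keeping their areas fixed. The projections stay disjoint. The motion of each rectangle is affine and area preserving, so it is generated locally by a quadratic streamfunction. Multiply these streamfunctions by cutoffs with disjoint supports and add them. The resulting $H$ is independent of $\eps$ and carries the first configuration exactly to the second.

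Finish by reversing the break-up of $\gamma^+$, and fit all the stages into $|t|\le\iota/2$. The bound on $\nabla\Xi$ follows from $\int_0^1|k_\eps'|^2\lesssim1/\eps$.
\end{proof}

\subsection{Step II: Proof of Proposition \ref{prop:layers}}
Dilating a layer by $r$ multiplies its height and $A$ by $r$, and $B$ by $1/r$. We may therefore take $r=1$. The target is the profile $(\frac12p_0(2y),\beta_0(2y))$.

\begin{lemma}\label{lem:exchange}
Let $\gamma^\pm$ be given by \eqref{eq:split} or \eqref{eq:shift}. Let $(p,\beta^-)$ and $(p,\beta^+)$ be profiles, and let $I=[y_c-2\iota,y_c+2\iota]\subset(0,1)$. Suppose that $p'=1$ and $\beta^\pm=\gamma^\pm(\cdot-y_c)$ on $I$, and that $\beta^+=\beta^-$ on $(0,1)\setminus I$. Then the two columns of period one are joined by a layer with the periods and bounds of Proposition \ref{prop:layers}(ii) for $r=1$.
\end{lemma}
\begin{proof}
\emph{Making room.} We widen the $M$ cells in a period one at a time. Fix a smooth nondecreasing function $\Theta$ with $\Theta(t+1)=\Theta(t)+1$ and $\Theta=0$ on $[-\frac14,\frac14]$. On the slab $0\le z\le M^2+M$, define
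\[
\vartheta(y,z)=y_c+y/M+(M-1)\Theta(y/M)+\Theta(z/M)\qquad\text{for }M/2\le z\le M^2+M/2 .
\]
In the two remaining strips, use cutoffs in $z/M$ to interpolate from this expression to $y$ near the bottom and to $y+M$ near the top. The functions being interpolated differ by $O(M)$. Hence
\[
\vartheta(y+M,z)=\vartheta(y,z)+M,\qquad\partial_y\vartheta>0,\qquad|\nabla\vartheta|+|\nabla^2\vartheta|\lesssim1 .
\]
Take the streamfunction $\psi=p(\vartheta)$. For $j=1,\dots,M$, on the band where $\vartheta\in[j,j+1]+M\mathbb Z$, put $\xi=\beta^\pm(\vartheta)$ for $\pm(z-jM)>0$. Then $\xi$ is smooth except for jumps on the segments $\{z=jM,\ |y|<\iota M\}$ and their periodic copies. Off these segments the defect is zero, and the contribution to $B$ is $O(M^2)$.

We remove each jump inside the window $|y|,|z-jM|\le2\iota M$. The windows are disjoint, and there are $M$ of them in a period of length $M$. Their cost per unit area is therefore the cost of one window, averaged in $x$. Shift $z$ so that the window is centered at the origin. Inside it, $\psi=p(y_c)+y/M$, and $\xi=\gamma^\pm(y/M)$ for $\pm z>0$.

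\emph{Accelerating the stream.} In these two formulas, replace $y/M$ by
\[
Y=y\Big(\frac1M+U\omega\Big),\qquad
\omega(y,z)=\frac1m\sum_{i=0}^{m-1}\chi\Big(\frac{y}{2^i\iota}\Big)\chi\Big(\frac{z}{2^i\iota}\Big).
\]
Nothing changes near the boundary of the window, and the defect is still zero for $z\ne0$. The Hessians of the $m$ summands of $y\omega$ have disjoint supports and $L^2$ norms $O(1/m)$. Thus $\int|\nabla^2Y|^2\lesssim U^2/m$. Lemma \ref{lem:parts}, with a cutoff at scale $M$ equal to one on the window, gives
\[
\int_{\text{window}\setminus\{z=0\}}|\nabla\xi|^2\lesssim\int_{\text{window}\cap\{|Y|<\iota\}}|\nabla Y|^2\lesssim1+\int|\Delta Y|\lesssim MU .
\]

We claim that $|Y|>\iota$ whenever $|z|\le\iota<|y|$. This is clear if $|y|>\iota M$. Otherwise $2^{i-1}\iota<|y|\le2^i\iota$ for some $1\le i\le m-1$, and then
\[
|Y|>U\iota\,2^{i-1}\,\frac{m-i}{m}\ge2\iota\,\frac{i(m-i)}m\ge\iota .
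\]
The jump is therefore confined to the core $|y|,|z|\le\iota$. There $Y=U'y$ with $U'=U+1/M$, and the flow is uniform.

\emph{Rearranging the stream.} In the core, use Lemma \ref{lem:cross} to redefine
\[
\bu=(-\alpha U'H_Y,\ H_X,\ U'),\qquad\xi=\Xi,\qquad\text{evaluated at }(t,X,Y)=(z,\,x/\alpha,\,U'y).
\]
These fields are smooth and agree with the previous ones near the boundary of the core. They satisfy
\[
\nabla\cdot\bu=0,\qquad\bu\cdot\nabla\xi=U'E_X=\partial_x(\alpha U'E).
\]
Since $\alpha U'\lesssim1$, we have $|\nabla\bu|+|\nabla\xi|\lesssim\alpha^{-1}(|\nabla^2H|+|\nabla\Xi|)$. Since $dy=dY/U'$, the core contributes $O(\eps^2\alpha^2U)$ to $A$ and $O(1/(\eps\alpha^2U))$ to $B$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:layers}]
(i) Join the standard profile to the target by linear interpolations through $(p_0,p_0')$ and $(\frac12p_0(2y),p_0'(2y))$. The flux is positive along this path $(p_t,\beta_t)$, $0\le t\le1$. After multiplying $\beta_t$ by a function of $t$, we may assume that the flux is identically $F_0$. Put $\psi=p_{z/h}(y)$ and $\xi=\beta_{z/h}(y)$. As $h\ge1$, we have $B\lesssim h$. The defect is $O(1/h)$, and its mean in $y$ vanishes because the flux is constant. It is therefore the $y$-derivative of a periodic function of size $O(1/h)$, and $A\lesssim1/h$.

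(ii) We stack three layers. The first is given by Lemma \ref{lem:exchange}, with $p=p_0$, $y_c=\frac12$ and the pair \eqref{eq:split}.

In the second, we move the two stripes apart together with their streamlines. For $0\le t\le1$, let $y_1=\frac12-\frac t4$, $y_2=\frac12+\frac t4$ and
\[
\tilde\beta_t(y)=\gamma\big(2(y-y_1)\big)+\gamma\big(2(y-y_2)-\tfrac18\big).
\]
The centers of the stripes stay at least $1/16$ apart. Take the linear path from $p_0$ to $\frac12p_0(2y)$, and modify it with cutoffs within $2\sigma$ of these centers so that it equals $y-y_i$ near stripe $i$. The modification is trivial at $t=0$ and $t=1$. Call the result $\tilde p_t$, and put $\psi=\tilde p_z(y)$ and $\xi=\tilde\beta_z(y)$. On each stripe, $\xi$ is a function of $\psi$. This layer therefore has height one, $A=0$ and $B\lesssim1$.

The third layer is given by Lemma \ref{lem:exchange}, with $p=\frac12p_0(2y)$, $y_c=\frac34$ and the pair \eqref{eq:shift}. It ends with the scalar $\gamma(2y-\frac12)+\gamma(2y-\frac32)=\beta_0(2y)$, as required.
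\end{proof}

\section{Removing the fast streams: Proof of Proposition \ref{prop:cutoff}}\label{sec:cutoff}
We work in $\mathbb R^2$ with $l_y$-periodic objects. All counts and sums of squares are per unit length in $y$: they are taken over one period and divided by $l_y$. A square $S$ has side $r_S$, and $tS$ denotes its concentric dilate. We use Trudinger's inequality \cite{Tr} in the following form: if $f\in H^1(S)$ has mean zero, then
\begin{equation}\label{eq:trud}
\big|S\cap\{|f|>t\}\big|\lesssim|S|\exp\Big(-c\,t^2\Big/\int_S|\nabla f|^2\Big)
\end{equation}
for all $t>0$, with a universal $c>0$.

\paragraph{A stopping-time decomposition.}
Call $S$ \emph{heavy} if $\int_{9S}|\nabla^2\psi|^2>V^2$. Start from a grid of squares of side $l_y/\lceil l_y\rceil\in[\ell/2,\ell]$, which form generation zero. Repeatedly divide each heavy square of generation less than $J$ into four. Each generation contains $O(n)$ heavy squares. The final tiling therefore has $O(nJ)$ squares of positive generation. It has $O(n)$ heavy squares, all of generation $J$. From now on, $S$ and $S'$ belong to this tiling.

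If $5S$ meets $5S'$, then $r_{S'}\ge r_S/4$. Otherwise $r_{S'}\le r_S/8$, and $9S$ contains the ninefold dilate of the parent of $S'$. Then $S$ is heavy and of generation less than $J$, which is impossible. It follows that each $5S$ meets only $O(1)$ of the squares $5S'$. Let $\bs v_S$ be the mean of $\nabla\psi$ over $5S$, and put
\[
a_S=\Big(\int_{5S}|\nabla^2\psi|^2\Big)^{1/2},\qquad\text{so that}\qquad\sum_Sa_S^2\lesssim\PP=nV^2 .
\]
Call $S'$ a \emph{neighbor} of $S$ if it meets $3S$. In that case $|5S\cap5S'|\gtrsim r_S^2$, and Poincar\'e's inequality gives $|\bs v_S-\bs v_{S'}|\lesssim a_S+a_{S'}$. Summing over all such pairs with $S$ of positive generation, we obtain
\[
\sum|\bs v_S-\bs v_{S'}|\lesssim(nJ)^{1/2}(nV^2)^{1/2}\le nU .
\]
By averaging, there is a level $U_*\in[U,2U]$ such that only $O(n)$ of these pairs satisfy $|\bs v_{S'}|\le U_*<|\bs v_S|$.

Call $S$ \emph{fast} if $|\bs v_S|>\max\{U_*,C_0a_S\}$, and \emph{slow} otherwise. A slow square that is not heavy has $|\bs v_S|\le U_*$, because $C_0a_S\le C_0V\le U$. Hence only $O(n)$ fast squares of positive generation have a slow neighbor.

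\paragraph{Definition of $g$.}
Let $S$ be fast, and take $C_0$ large. Then $3S\subset\{0<z<1\}$. Otherwise $\nabla\psi$ would vanish on a fifth of $5S$, and Poincar\'e's inequality would give $|\bs v_S|\lesssim a_S$.

Let $C_\rho$ be the circle of radius $\rho$ about the center of $S$. The Sobolev inequality on $C_\rho$ and Poincar\'e's inequality on $5S$ give
\[
\int_{3r_S/4}^{r_S}\sup_{C_\rho}|\nabla\psi-\bs v_S|^2\,d\rho\lesssim r_S\,a_S^2 .
\]
For at least half of these radii, therefore, $|\nabla\psi|\ge|\bs v_S|/2$ on all of $C_\rho$. Let $\chi_S$ be the radial Lipschitz function that decreases from one to zero at a constant rate on this set of radii, and has zero derivative almost everywhere else. Then $\chi_S=1$ on $S$, its support lies in $3S$, and $|\nabla\chi_S|\lesssim1/r_S$. Define
\[
g=1-\max_{S\text{ fast}}\chi_S ,
\]
with $g=1$ if there are no fast squares. This function equals one on $z=0$ and vanishes on every fast square.

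Fast squares of generation zero can exist only if $l_y\le1$, since $3S\subset\{0<z<1\}$. Each of them then fills a horizontal strip together with its periodic copies. If there are any, redefine $g$ to be zero above the lowest such strip. The new function is still Lipschitz. Below that strip, the only fast squares of generation zero that affect $g$ are those of the strip itself, and their number is $1/\ell\le n$.

On a slow square $S'$, the function $\chi_S$ vanishes unless $S'$ is a neighbor of $S$. We conclude that, almost everywhere,
\[
|\nabla g|\le\max_{S\in\mathcal B}|\nabla\chi_S|
\]
for a family $\mathcal B$ of $O(n)$ fast squares. This proves (i).

\paragraph{Proof of (ii).}
Let $\zeta_S\ge0$ be a cutoff equal to one on $3S$ and supported in $5S$, with $\zeta_S+r_S|\nabla\zeta_S|\lesssim1$. For $S\in\mathcal B$, apply Lemma \ref{lem:parts} with $\zeta_S$ and $\Phi(\bs p)=\bs p/\max\{|\bs p|,|\bs v_S|/2\}$. The product $\Phi(\nabla\psi)\cdot\nabla\psi$ is nonnegative, and it equals $|\nabla\psi|$ almost everywhere on $\{\nabla\chi_S\ne0\}$. Thus
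\[
\int_W|\nabla\psi||\nabla\chi_S|\lesssim\frac\lambda{r_S}\Big(r_S+\frac{r_Sa_S}{|\bs v_S|}\Big)\lesssim\lambda .
\]
Summing over $\mathcal B$ gives (ii).

\paragraph{Proof of (iii).}
Only slow squares contribute. Take $\Phi(\bs p)=(|\bs p|-3U)_+\,\bs p/|\bs p|$. This map is $1$-Lipschitz, $\Phi(\bs p)\cdot\bs p\ge0$ everywhere, and $\Phi(\bs p)\cdot\bs p\ge|\bs p|^2/4$ for $|\bs p|>4U$. If $S$ is slow, then $|\Phi(\nabla\psi)|\le|\nabla\psi-\bs v_S|+C_0a_S$. Put $Z_S=5S\cap\{|\nabla\psi|>3U\}$. Lemma \ref{lem:parts}, followed by the Cauchy--Schwarz and Poincar\'e inequalities, gives
\[
\int_{S\cap W\cap\{|\nabla\psi|>4U\}}|\nabla\psi|^2\lesssim\lambda\,a_S|Z_S|^{1/2}.
\]
For the $O(n)$ heavy squares, $|Z_S|^{1/2}\lesssim2^{-J}\ell$ and $\sum a_S\lesssim nV$. For the other slow squares, $a_S\le V$ and $|\nabla\psi-\bs v_S|>U$ on $Z_S$. If $C_0$ is large enough, \eqref{eq:trud} then gives
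\[
|Z_S|^{1/2}\lesssim\ell\exp\big(-2JV^2/a_S^2\big)\le2^{-J}\ell\,a_S/V ,
\]
and $\sum a_S^2/V\lesssim nV$. Each family thus contributes $O(2^{-J}\ell\lambda nV)$. \qed

\section{Time-periodic flows: Proof of Theorem \ref{thm:unsteady}}\label{sec:unsteady}
The upper bound is \eqref{eq:easy}, and it suffices to prove the lower bound in two dimensions. We let a lattice of hot blobs rise with unit speed, and split each blob repeatedly into four as it approaches the wall. Dyadic rearrangements of this kind are familiar from the theory of mixing \cite{Depauw,ACM}, and Kumar \cite{K2} uses localized flows to translate small squares in another problem.

\subsection{The parent construct}
Let $D=(-\frac12,\frac12)^2$, with coordinates $X=(X_1,X_2)$ parallel to $(y,z)$, and let $\mathcal C=\{\pm\frac14\}^2$. Fix $G_0\in C_c^\infty(D)$, even in $X_2$, with $G_0=X_1$ on $[-\frac38,\frac38]^2$. Define the blob
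\[
\Xi_\eps(X)=k_\eps\big(\tfrac{X_1}\sigma+\tfrac12\big)\,k_\eps\big(\tfrac{X_2}\sigma+\tfrac12\big)\,\one_{\sigma D}(X).
\]
It is smooth and even in $X_2$, and its integral is $\sigma^2$.

\begin{lemma}\label{lem:packet}
Let $0<\eps,\eps'\le1/10$ with $\frac12\le\eps'/\eps\le2$. There are smooth functions $G,H,\Xi$ of $(\tau,X)\in[0,1]\times D$, compactly supported in $X$, with the following properties.
\begin{enumerate}
\item[(i)] Near $\tau=0$, $(G,H,\Xi)=(G_0,0,\Xi_\eps)$. Near $\tau=1$,
\[
(G,H,\Xi)=\sum_{a\in\mathcal C}\big(\tfrac12G_0,\,0,\,\Xi_{\eps'}\big)\big(2(X-a)\big).
\]
\item[(ii)] $\nabla^\perp G=\bs e_z$ on the support of $\Xi$.
\item[(iii)] For each $\tau$, $|\nabla G|+|\nabla H|+|\Xi|\lesssim1$ and $\int_D\big(|\nabla^2G|^2+|\nabla^2H|^2+|\nabla\Xi|^2\big)\lesssim1/\eps$.
\item[(iv)] For each $\tau$, the function $f=\partial_\tau\Xi+\nabla^\perp H\cdot\nabla\Xi$ satisfies $|\int_Df\varphi|\lesssim\eps\norm{\nabla\varphi}_{L^2(D)}$ for all $\varphi\in H^1(D)$.
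\end{enumerate}
\end{lemma}
\begin{proof}
We keep $G=G_0$ until the last stage. First, with $H=0$, interpolate linearly from $\Xi_\eps$ to $\sum_{a\in\mathcal C}\Xi_{\eps'}(2(X-\sigma a))$. This sum consists of four blobs in the four quarters of $\sigma D$. The difference of the two functions is bounded and has integral zero. It is $O(\eps)$ outside $O(1)$ horizontal and vertical strips of width $O(\eps)$. Property (iv) follows by subtracting the mean of $\varphi$ and using the trace inequality on horizontal and vertical lines. In all later stages $f=0$.

Next, separate the quarters by two shears. Move the upper pair to the right by $\sigma$ and the lower pair to the left by $\sigma$. Then move the two quarters lying in $|X_1|\ge\sigma$ upward by $\sigma$. The streamfunctions of these shears are piecewise linear in one variable. Round off their corners in the strips of width $\sim\eps$ where $\Xi$ vanishes, and multiply by a fixed cutoff. They then satisfy (iii).

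The four quarters are now disjoint closed squares of side $\sigma/2$. Translate them within $(-\frac38,\frac38)^2$, keeping them disjoint, until they are centered at the points of $\mathcal C$. This motion is generated by linear streamfunctions multiplied by moving cutoffs, all independent of $\eps$.

Finally, with $H=0$ and $\Xi$ fixed, interpolate $G$ linearly to its final value. Both end values satisfy (ii).
\end{proof}

\subsection{Assembly}
Take $\delta=\PP^{-1/3}$, and define $r_k$ and $K$ by \eqref{eq:scales}. For $0\le k\le K$, set
\[
\eta_k=2^{-\min\{k,K-k\}/3},\qquad\eps_k=\frac{\eta_k^2}{10},\qquad h_k=\frac{\eta_k^3r_k^2}{r_K}=2^{\max\{K-2k,0\}}r_k .
\]
Then $\sum_k\eta_k\lesssim1$, $2\le h_k/h_{k+1}\le8$ and $h_0\le2c$.

Consider a grid of squares of side $r_0$ that rises with unit speed and is symmetric about $z=\frac12$ at $t=0$. We say that a moving dyadic square of side $r_k$ carries a \emph{packet} of generation $k$ if, inside it, $\psi=r_kG_0(X)$ and $\xi=\Xi_{\eps_k}(X)$. Here $X\in D$ is the rescaled position in the square, and $\bu=\nabla^\perp\psi$. Each square of the grid carries a packet of generation zero as its center passes $z=\frac12$.

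In the upper half, a packet of generation $k$ travels unchanged until its center is at distance $5h_k$ from the top wall. What happens during the next $h_k$ units of time depends on $k$.
\begin{itemize}
\item If $k<K$, we apply Lemma \ref{lem:packet} with $(\eps,\eps')=(\eps_k,\eps_{k+1})$ and set
\[
\psi=r_kG+\frac{r_k^2}{h_k}H,\qquad\xi=\Xi,
\]
where $\tau$ is the elapsed time divided by $h_k$. By (ii), the defect is $f/h_k$. The result is four packets of generation $k+1$, whose centers are at distance at least $4h_k-r_k/4>5h_{k+1}$ from the wall.
\item If $k=K$, we let $\psi$ and $\xi$ decay to zero by a smooth cutoff in $\tau$. They remain zero in that square afterwards.
\end{itemize}
The earlier history of each square is defined by requiring $\psi$ and $\xi$ to be invariant under $(t,z)\mapsto(-t,1-z)$. Each packet is compactly supported in its own square, so we obtain a smooth trial pair with time period $r_0$.

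The unchanged packets of generation zero have no defect, and they contribute $O(r_0^{-2})$ to $B$ because $\eps_0=1/10$. All other squares of generation $k$ lie within distance $O(h_k)$ of a wall, so at any time there are $O(h_k/r_k^2)$ of them per unit length. By (iii), each contributes $O(1/\eps_k)$ to $B$. By (iv), the integral of the defect against a function $\varphi$ over a splitting square $S$ is $O(\eps_kr_k^2/h_k)\norm{\nabla\varphi}_{L^2(S)}$. These squares are disjoint, so the Cauchy--Schwarz inequality bounds their joint contribution to $A$. The decaying packets are covered by \eqref{eq:wall}, since $\eps_K=1/10$ and $h_K=r_K$. Altogether,
\[
A\lesssim r_K+\sum_k\frac{\eps_k^2r_k^2}{h_k}\lesssim r_K\sum_k\eta_k\lesssim\delta,\qquad
B\lesssim\frac1{r_0^2}+\sum_k\frac{h_k}{\eps_kr_k^2}\lesssim\frac1{r_0^2}+\frac1{r_K}\sum_k\eta_k\lesssim\frac1\delta+\frac1{\ell^2}.
\]
At distance more than $6h_0$ from both walls, the mean of $u_z\xi$ in $y$ and $t$ equals $\sigma^2$. Elsewhere $|u_z\xi|\lesssim1$. Hence $F\ge\sigma^2/2$ if $c$ is small enough. Since $A+B^2/\PP\lesssim\PP^{-1/3}+(\ell^4\PP)^{-1}$, Proposition \ref{prop:var} proves Theorem \ref{thm:unsteady}. \qed

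\section{Discussion}\label{sec:discussion}
Theorems \ref{thm:steady} and \ref{thm:unsteady} settle the order of the optimal heat transfer between no-slip walls for all values of the parameters. They do not identify the optimal prefactors. In particular, they leave open whether time dependence improves the prefactor in a fixed three-dimensional domain. We close with two consequences.

\subsection{Dissipation of a passive scalar}
Fix a two-dimensional domain, and consider $\partial_tT+\bu\cdot\nabla T=\kappa\Delta T$ with the same boundary conditions and $\av{|\nabla\bu|^2}\le1$. After rescaling, this is our problem with $\PP=\kappa^{-2}$. As $\kappa\to0$, the largest dissipation rate $\kappa\av{|\nabla T|^2}$ is therefore of order $\kappa^{1/3}|\log\kappa|^{-4/3}$ among steady flows. Among time-periodic flows it is of order $\kappa^{1/3}$, which is the rate obtained in \cite{K} with steady three-dimensional flows.

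\subsection{Rayleigh--B\'enard convection}
A steady solution of the Boussinesq equations between no-slip isothermal walls satisfies \eqref{eq:T} and
\[
\bu\cdot\nabla\bu+\nabla p=Pr\,\Delta\bu+Pr\,Ra\,T\bs e_z .
\]
Its Nusselt number is $Nu=Q(\bu)$. The classical bound $Nu\lesssim Ra^{1/2}$ \cite{Howard,DC} improves as follows.

\begin{corollary}
For $Ra\ge2$, every steady two-dimensional solution satisfies $Nu\lesssim Ra^{1/2}/\log^2Ra$, uniformly in the Prandtl number and the aspect ratio.
\end{corollary}
\begin{proof}
We may assume $Nu\ge2$. Testing the momentum equation with $\bu$ gives $\PP:=\norm{\nabla\bu}^2=Ra\,(Nu-1)\ge Ra$. Theorem \ref{thm:steady} then yields $Nu^3\lesssim Ra\,Nu/\log^4Ra$.
\end{proof}

\appendix
\section{Derivation of the variational bound: Proof of Proposition \ref{prop:var}}\label{app}
Given a trial pair, put $\mu=(\PP/B)^{1/2}$. The field $\mu\bu(\mu t,\cdot)$ is admissible, and it is steady if the pair is. Let $\theta$ solve \eqref{eq:theta} for this field. Multiply that equation by $\xi(\mu t,\cdot)$, integrate by parts and take the long-time average. The boundary terms in time drop out because $\theta$ stays bounded in $L^2(\Omega)$. We obtain
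\[
\mu|F|\le\norm{\nabla\theta}\big(\mu A^{1/2}+B^{1/2}\big).
\]
Hence $Q-1=\norm{\nabla\theta}^2\ge F^2/(A^{1/2}+B\PP^{-1/2})^2\ge\frac12F^2/(A+B^2/\PP)$. \qed

\end{document}
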